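\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,fullpage,framed}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\hO}{\widehat O}
\newcommand{\tO}{\widetilde O}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\MA}{\mathsf{MA}}
\newcommand{\sk}{\mathsf{sk}}
\newcommand{\Wit}{\mathsf{Wit}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Batching Without Interaction:\\ Merlin--Arthur Proofs in Time $T^{2/3}$ for Bounded Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

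\begin{abstract}
We show that $k$ evaluations of a Boolean circuit of size $s$, on inputs of length $n$, have a Merlin--Arthur proof that can be checked in time $(\sqrt k\cdot s+kn)\cdot(ks)^{o(1)}$. The depth and degree of the circuit are arbitrary, and soundness is unconditional.

As a consequence, every deterministic computation with time $T$ and space $S$ (counting the input) has a Merlin--Arthur proof that can be checked in time $T^{2/3+o(1)}S^{1/3}$. The best previous protocol takes time $T^{3/4+o(1)}$ when $S=T^{o(1)}$, and saves nothing once $S\ge T^{1/3}$ (Williams--Xi, 2026). Ours saves a polynomial factor whenever $S\le T^{1-\Omega(1)}$. In particular, the number of satisfying assignments of any circuit with $n$ inputs and $2^{o(n)}$ gates can be certified in time $2^{2n/3+o(n)}$.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

A Merlin--Arthur ($\MA$) proof is a single message, checked by a verifier whose coins the prover never sees \cite{BM88}. At the level of polynomial time, such proofs are believed to be no stronger than $\mathsf{NP}$ certificates. Once exponents are counted they are surprisingly powerful. A basic task is to find out which computations they can certify polynomially faster than the computations can be run.

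\paragraph{Low-degree computations.}
Williams \cite{Wil16} showed that $k$ evaluations of an arithmetic circuit with $n$ inputs, size $s$ and degree $d$ can be certified in time $\tO(k(n+d)+s)$. This gives proofs of cost $2^{n/2+o(n)}$ for the permanent and for counting the satisfying assignments of a formula. Protocols for many other problems followed (see \cite{ACJRW23}). The method does not apply to a generic sequential computation, whose degree may be exponential in its running time.

\paragraph{Bounded-space computations.}
With interaction, time $T$ and space $S\ge n$ can be verified in time $\mathrm{poly}(S)\cdot T^{o(1)}$ with an efficient prover \cite{RRR16,BGHK25,CHKX26}. Without interaction, no polynomial saving was known until the recent work of Williams and Xi \cite{WX26}. They ask which time-$T$ computations have $\MA$ proofs of cost $T^{1-\varepsilon}$, and they achieve $T^{3/4+o(1)}$ when the space and the input length are $T^{o(1)}$. Their general bound \cite[Theorem 3.1]{WX26} contains the term
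\begin{equation}\label{eq:WX}
T^{3/4}\cdot\max(n,S^2)^{1/8}\cdot S^{1/2},
\end{equation}
which reaches $T$ at $S=T^{1/3}$. By comparison, the classical simulation with two quantifiers runs in time about $\sqrt{TS}$ \cite{Nep70}, and so remains useful for $S$ almost as large as $T$. This leaves two questions:

\begin{quote}
Does every computation whose space is polynomially smaller than its running time have a polynomially cheaper $\MA$ proof? For small space, can the exponent $3/4$ be lowered?
\end{quote}

\paragraph{Batch verification.}
Once the prover names $k$ intermediate configurations, the verifier is left with $k$ statements about short computations. So both questions lead to batch verification. The batching protocol of Berger, Goyal, Hong and Kalai \cite{BGHK25}, which builds on \cite{RRR16,RRR18,RR20}, has the prover send \emph{checksums} taken across the $k$ executions. Either the checksums bind the prover to a table that differs from the prescribed one in few executions, or they force so many differences that sampling finds one. Their protocol uses interaction to exploit each alternative. We show how to exploit both with one message.

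\subsection{Our Results}

Our main result certifies $k$ evaluations of any circuit for the price of about $\sqrt k$ of them.

\begin{theorem}[Batch $\MA$, Informal]\label{thm:inf-batch}
Let $C$ be a Boolean circuit of size $s$ and let $u_1,\ldots,u_k\in\{0,1\}^n$. The statement $C(u_1)=\cdots=C(u_k)=1$ has an $\MA$ proof whose length and verification time are $(\sqrt k\cdot s+kn)\cdot(ks)^{o(1)}$.
\end{theorem}

The term $kn$ is the cost of reading the statement. Circuits with many outputs are covered by making the claimed outputs part of $u_i$. The formal statement is Theorem~\ref{thm:batch}.

\paragraph{Applications to bounded-space computations.}
Theorem~\ref{thm:inf-batch} leads to a positive answer to both questions.

\begin{theorem}[$\MA$ Proofs for Bounded Space, Informal]\label{thm:inf-TS}
A deterministic computation with time $T$, space $S$, and random access to an input of length $n\le T$ has an $\MA$ proof whose length and verification time are
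\[
\bigl(T^{2/3}S^{1/3}+\sqrt{Tn}\bigr)\cdot T^{o(1)} .
\]
The prover runs in time $T^{4/3+o(1)}$.
\end{theorem}

The first term dominates when $n\le S$. The cost is at most $T^{1-\delta/3+o(1)}$ whenever $n,S\le T^{1-\delta}$, and it is $T^{2/3+o(1)}$ when $S=T^{o(1)}$ and $n\le T^{1/3}$.

\begin{corollary}\label{cor:sat}
Let $C$ be a circuit of any depth with $n$ inputs and $2^{o(n)}$ gates. The number of satisfying assignments of $C$, and the truth value of any fully quantified statement over $C$, have $\MA$ proofs of length and verification time $2^{2n/3+o(n)}$.
\end{corollary}

The previous bound for both problems was $2^{3n/4+o(n)}$ \cite[Corollaries 1.1 and 1.2]{WX26}.

\begin{remark}
We do not know whether $2/3$ is optimal. Reaching the exponent $1/2$ of the low-degree case remains open. The protocol of \cite{WX26} also keeps some advantages. For small space and input its prover runs in time $T^{49/48+o(1)}$. Moreover, our term $\sqrt{Tn}$ is at most \eqref{eq:WX} for $n\le T^{2/3}$, but their bound can be smaller for longer inputs.
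\end{remark}

\subsection{Additional Related Work}

The closest work is \cite{WX26}, and we share its outer framework. It expresses correctness by a quadratic polynomial that is nonnegative on integer vectors, decodes the prover's message to an integer table, and uses inner products between different rows to check the polynomial. The way we enforce NAND gates also appears there. Our contributions are the sketch of Lemma~\ref{lem:sketch} and the norm check of Lemma~\ref{lem:norm}.

The sketch combines several known tools. Evaluating a polynomial at a point of an extension field through a curve over a subfield is an idea from the multipoint evaluation algorithm of Bhargava, Ghosh, Kumar and Mohapatra \cite{BGKM22}. The passage from one variable to many is as in Kedlaya and Umans \cite{KU11}, and Taylor expansion modulo a prime power is used in \cite{BGGKU22}. We use the expander of Guruswami, Umans and Vadhan \cite{GUV09}, whose linearity was noted by Cheraghchi \cite{Che09}, and the proof of Lemma~\ref{lem:one} adapts their interpolation argument. Describing a sparse error by a short linear recurrence is the classical approach to BCH decoding \cite{Mas69}.

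\section{Technical Overview}

In this section we ignore subpolynomial factors and put $w=\sqrt k$. Let $x$ be the \emph{prescribed table}, whose $i$-th row $x_i$ lists the wire values of $C(u_i)$. The verifier can afford to compute $w$ rows, and to read $w$ further vectors of the same length.

\paragraph{The interactive protocol of \cite{BGHK25}.}
There the rows are transcripts, and the prover sends a checksum of each column. At most one table near the prescribed one has these checksums. The GKR protocol \cite{GKR15} rules that table out if it is invalid, which leaves the prover with a claim that is far from true. An interactive proof of proximity then turns this distance into a false claim about a small sample of rows. We keep the checksums and the decoding around the prescribed table, and we replace the two interactive steps.

\subsection{Creating Distance with One Message}

Give row $i$ a label $\alpha_i$ in a suitable ring. Our checksums are the power sums $\sum_i\alpha_i^rx_i$ for $r=O(w)$. Each depends on every row, so the verifier cannot recompute any of them.

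We therefore construct about $w$ overlapping sets of rows, called \emph{cells}, each of size at most $w$. The \emph{sketch} of a table consists of a few weighted sums over each cell. The prover supplies a sketch, and the verifier recomputes it on a random cell. Our main lemma says that a sketch which is wrong on only $t$ cells yields the power sums of a table $x'$ that differs from $x$ in about $t$ rows. So a prover who survives the test is bound to such an $x'$. We also show that the entries of $x'$ are small integers.

The prover communicates a sketch by sending a table with about $w$ nonzero rows that has this sketch. Every linear relation among the entries of a sketch then holds automatically.

\subsection{Checking the Decoded Table}

With slack variables, a gate becomes a linear equation on bits, and linear equations can be tested on sums of rows. It remains to check that $x'$ is Boolean. If each entry $y$ is accompanied by $1-y$, an integer row is Boolean exactly when its norm is as small as possible. So we must verify $\ip{x'_i}{x'_i}$ for all $i$, without knowing where $x'$ differs from $x$.

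The power sums are the first coefficients of the series $F(z)=\sum_ix'_i/(z-\alpha_i)$ in $1/z$. By partial fractions,
\[
\ip FF=\sum_i\frac{\ip{x'_i}{x'_i}}{(z-\alpha_i)^2}+\sum_i\frac{2c_i}{z-\alpha_i},
\qquad\text{where}\quad c_i=\sum_{j\ne i}\frac{\ip{x'_i}{x'_j}}{\alpha_i-\alpha_j}.
\]
The prover sends the $k$ scalars $c_i$, and the verifier checks the first $2w$ coefficients of this identity. This creates distance: to hide one wrong norm, the prover must falsify about $w$ of the $c_i$. A random cell $J$ is then likely to contain a false one.

The verifier still cannot compute $c_j$ for $j\in J$, since it involves every row. But it knows the part $F^J$ of $F$ that comes from $J$. The residues of $\ip{F^J}{F-F^J}$ inside $J$ give the values $c_j$. Its residue at $\alpha_i$, for $i\notin J$, depends only on row $i$ and the rows of $J$. So we use the sketch a second time. For every cell $J$, the prover sends the sketch of the scalar table of outside residues. The verifier tests it on a second random cell $A$, using the rows in $J\cup A$.

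One danger remains. The prover may err on a few cells of this second sketch, and the resulting sparse error could lie inside $J$ and cancel the false $c_j$. To prevent this, we divide the residues by $V_J(\alpha_i)$ before sketching, where $V_J$ is the polynomial that vanishes on the labels of $J$. When the verifier multiplies back by $V_J$, any sparse error inside $J$ disappears.

\subsection{Efficiency Gain over the Williams--Xi Protocol}

The protocol of \cite{WX26} encodes the matrix of all inner products with a tensor code and checks a sequence of its partial traces. The prover sends the entries that the verifier cannot afford to compute, and balancing the two costs gives the exponent $3/4$. In our protocol, the inner products cost one scalar per row and a few scalars per pair of cells. This is about $k$ scalars in total, which is no more than the statement itself.

\subsection{Bounded-Space Computations}

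Cut a computation into $k$ pieces of $T/k$ steps. The configurations between the pieces cost $kS$, and the batch proof costs $\sqrt k\cdot T/k$. The two balance at $k=(T/S)^{2/3}$.

\section{Preliminaries}

We use the following conventions.
\begin{itemize}
\item Logarithms are base 2, and $\tO$ hides polylogarithmic factors. Algorithms run on a word RAM.
\item Circuits have NAND gates of fan-in two. The size of a circuit counts its inputs and gates.
\item A \emph{table} over a ring $R$ is a map $x:I\to R^b$. Its \emph{rows} are the vectors $x_i$, and its \emph{support} is the set of indices of nonzero rows. We write $\ip\cdot\cdot$ for the standard bilinear form.
\end{itemize}

\begin{definition}[$\MA$ protocol]
In an $\MA$ protocol the prover sends one message, and the verifier then tosses coins and decides. On a yes-instance, the prescribed message is accepted with probability 1. On a no-instance, every message is accepted with probability at most $1/3$.
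\end{definition}

\subsection{Parameters}\label{sec:par}

Fix a batch size $k$ and a circuit size $s$, and let $N=ks$. We assume that $N$ exceeds a large constant, since otherwise the verifier can do all the work itself. The notation $\hO$ hides a factor $2^{O(\sqrt{\log N\log\log N})}$. Put
\[
\lambda=\lceil\log N\rceil,\qquad \Delta=2^{\lceil\sqrt{\lambda\log\lambda}\,\rceil},\qquad \ell=10\lambda^2,
\]
and let $q$ be the least power of two that is at least $\lambda^2\Delta$. By repeating statements, we assume $k=q^f$ for an integer $f\ge1$. This multiplies $k$ by at most $q$. We leave $N$ unchanged, so $\log k\le2\lambda$.

Let $m$ and $h$ be the least positive integers with $\Delta^m\ge\sqrt k$ and $\Delta^h\ge5q^m$, and put
\[
w=\Delta^m,\qquad\Lambda=\ell^{h+1}.
\]
The integers $f,m,h$ are $O(\sqrt{\lambda/\log\lambda})$, and $q/\Delta\le2\lambda^2$. Hence
\begin{equation}\label{eq:par}
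m\le h,\quad 4fh\Delta\le q,\quad \sqrt k\le w\le k,\quad q,\Lambda=\hO(1),\quad w\le q^m\le q^h=\hO(\sqrt k).
\end{equation}

\subsection{A Linear Lossless Expander}

We index the statements by the field $I=\F_q[Y]/(\Phi)$, where $\Phi$ is monic and irreducible of degree $f$. The irreducible polynomials we need can be found deterministically in time $\mathrm{poly}(\lambda)$ \cite{Sho90}. For $a\in I$ and $y\in\F_q$, let $a[y]$ be the value at $y$ of the representative of $a$ of degree less than $f$. Define
\[
H_y(a)=\bigl(a[y],\,(a^{\Delta})[y],\,\ldots,\,(a^{\Delta^{m-1}})[y]\bigr)\in\F_q^m .
\]

\begin{theorem}[{\cite[Theorem 3.3]{GUV09}}]\label{thm:GUV}
For every $Z\subseteq I$ with $|Z|\le\Delta^m$, the set $\{(y,H_y(a)):y\in\F_q,\ a\in Z\}$ has at least $\bigl(q-(f-1)(\Delta-1)m\bigr)|Z|$ elements.
\end{theorem}

Since $\Delta$ is a power of two, $H_y$ is $\F_2$-linear. Let $U_y$ be its kernel. A \emph{bucket} is a coset of $U_y$ in $I$, tagged with $y$. There are at most $q^m$ buckets for each $y$, and every index lies in $q$ buckets.

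\begin{lemma}[Buckets]\label{lem:bucket}
A set $Z\subseteq I$ with $|Z|\le w$ meets at least $3q|Z|/4$ buckets. At least half of the points of $Z$ are the only point of $Z$ in some bucket.
\end{lemma}
\begin{proof}
The first claim is Theorem~\ref{thm:GUV} with \eqref{eq:par}. Suppose $n_1$ buckets meet $Z$ once and $n_2$ meet it more often. Then $n_1+n_2\ge3q|Z|/4$ and $n_1+2n_2\le q|Z|$, so $n_1\ge q|Z|/2$. Each point accounts for at most $q$ of these $n_1$ buckets.
\end{proof}

\subsection{Galois Rings}

We need both small integers and characteristic two, so we work in a Galois ring (see \cite{McD74}). Let $R_0$ be obtained from $\Z/2^\ell\Z$ by adjoining a root of a monic lift of the polynomial that defines $\F_q$. Let $R=R_0[\theta]$ be obtained by adjoining a root $\theta$ of a monic lift of $\Phi$. Then $R_0/2R_0=\F_q$ and $R/2R=I$. Every element is a power of 2 times a unit, and the units are the elements that are nonzero modulo 2. Ring operations, including inverting a unit, take time $\mathrm{poly}(\lambda)$. In the same way, each finite extension field $I'$ of $I$ equals $R'/2R'$ for a Galois ring $R'\supseteq R$.

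We write $\hat a$ for a fixed lift of a field element $a$, chosen in $R_0$ if $a\in\F_q$ and in $R$ if $a\in I$. Ring elements that are distinct modulo 2 differ by units, so Lagrange interpolation applies to them.

\begin{fact}\label{fact:lift}
In a commutative ring with $2^\ell=0$, if $a\equiv a'\pmod 2$ then $a^{2^\ell}=a'^{\,2^\ell}$.
\end{fact}
Indeed, squaring turns a congruence modulo $2^j$, $j\ge1$, into one modulo $2^{j+1}$. For $a$ in $I$ or in a finite extension of it, define its \emph{label}
\[
\alpha_a=\hat a^{\,4^\ell}.
\]
This does not depend on the lift. Labels of distinct elements are distinct modulo 2, because squaring is injective in a field of characteristic two.

\begin{fact}\label{fact:columns}
In a matrix over $R$ with $D$ rows and $k'$ columns, some set of at most $D$ columns generates all the columns. It can be found with $O(D^2k')$ ring operations. Any vector in the column span can then be expressed in terms of it with $O(D^2)$ operations. In particular, if $k'>D$, the kernel contains a vector with a coordinate equal to 1.
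\end{fact}
\begin{proof}
Run Gaussian elimination by row operations, always pivoting on an entry of the remaining submatrix with the fewest factors of 2. Each pivot divides all entries of that submatrix. So it clears its column in the remaining rows, and it divides every entry of its own row. Back substitution on the pivot columns therefore succeeds for every vector in the column span. For the last claim, express a non-pivot column in this way.
\end{proof}

\subsection{Partial Fractions}

We read $1/(z-\alpha)$ as the formal series $\sum_{r\ge0}\alpha^rz^{-r-1}$. The \emph{first $D$ coefficients} of a series are those of $z^{-1},\ldots,z^{-D}$. We write $G\approx G'$ if the first $2w$ coefficients of $G$ and $G'$ agree. For $J\subseteq I$, let $V_J(z)=\prod_{j\in J}(z-\alpha_j)$.

\begin{fact}\label{fact:unique}
If the first $|J|$ coefficients of $\sum_{j\in J}\frac{\eta_j}{z-\alpha_j}$ vanish, then all $\eta_j$ are zero. If the first $2|J|$ coefficients of $\sum_{j\in J}\bigl(\frac{\nu_j}{(z-\alpha_j)^2}+\frac{\eta_j}{z-\alpha_j}\bigr)$ vanish, then all $\nu_j$ and $\eta_j$ are zero.
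\end{fact}
\begin{proof}
Multiply the second series by $V_J^2$. The result is a polynomial that involves only negative powers of $z$, so it is zero. Modulo $(z-\alpha_j)^2$ it equals $(\nu_j+\eta_j(z-\alpha_j))\cdot V_{J\setminus\{j\}}^2$. The last factor is invertible modulo $(z-\alpha_j)^2$, since its value at $\alpha_j$ is a unit. So $\nu_j=\eta_j=0$. For the first series, multiply by $V_J$ instead.
\end{proof}

\begin{fact}\label{fact:fast}
Let $J,A\subseteq I$ and $\eta:J\to R$. The first $D$ coefficients of $\sum_j\eta_j/(z-\alpha_j)$ and of $\sum_j\eta_j/(z-\alpha_j)^2$ can be computed with $\tO(|J|+D)$ ring operations. The values $V_J(\alpha_i)$ and $\sum_{j\in J\setminus\{i\}}\eta_j/(\alpha_i-\alpha_j)$, for all $i\in A$, can be computed with $\tO(|J|+|A|)$ ring operations.
\end{fact}
\begin{proof}
Polynomial multiplication, division by a monic polynomial, and multipoint evaluation take quasi-linearly many operations over any commutative ring \cite[Chapters 8--10]{vzGG13}. Add the fractions along a binary tree to get one fraction with a monic denominator. Division gives its coefficients, and multipoint evaluation gives its values for $i\notin J$. For $i\in J$, split $J$ in half, evaluate the fraction of each half on the other half, and recurse.
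\end{proof}

\section{Our Batch $\MA$ Protocol}\label{sec:batch}

We prove a slightly more general statement, in which each $u_i$ has a prescribed witness that either party can compute. Other witnesses may exist. Theorem~\ref{thm:inf-batch} is the case of empty witnesses.

\begin{theorem}[Formal version of Theorem~\ref{thm:inf-batch}]\label{thm:batch}
Suppose both parties are given a circuit $C(u,v)$ of size $s$, a deterministic procedure $\Wit$ that maps any $u$ to a string $v$ in time $\tO(s)$, and statements $u_1,\ldots,u_k\in\{0,1\}^n$, where $n\ge1$. There is an $\MA$ protocol with the following properties.
\begin{itemize}
\item \textbf{Completeness:} If $C(u_i,\Wit(u_i))=1$ for all $i$, the prescribed message is always accepted.
\item \textbf{Soundness:} If $C(u_i,\cdot)$ is unsatisfiable for some $i$, every message is accepted with probability at most $1/3$.
\item \textbf{Complexities:} The message has $\hO(\sqrt k\,s+k)$ bits. The verifier runs in time $\hO(\sqrt k\,s+kn)$, and the prover in time $\hO(k^{3/2}s+k^2)$.
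\end{itemize}
\end{theorem}

\subsection{Our Ingredients}

\subsubsection{The Prescribed Table}

Introduce a variable for each input and gate of $C$, and a slack variable for each gate. For each of these variables $y$, add a partner $\bar y$. Let $b\le4s$ be the total number of variables, and let $\beta=b/2$. Consider the following integer equations:
\begin{enumerate}
\item $y+\bar y=1$ for every pair of partners;
\item $y_1+y_2+2y_3-y_4=2$ for every gate with inputs $y_1,y_2$, output $y_3$ and slack $y_4$;
\item the first $n$ inputs equal $u$, and the output of $C$ equals 1.
\end{enumerate}
Write them as $Ey=\tau(u)$. The matrix $E$ has $O(s)$ nonzero entries and does not depend on $u$. Only $n$ coordinates of $\tau(u)$ depend on $u$. On bits, a gate equation holds exactly when $y_3=\mathrm{NAND}(y_1,y_2)$ and $y_4=y_1\oplus y_2$.

The \emph{prescribed row} $x_i\in\{0,1\}^b$ is the assignment obtained by evaluating $C(u_i,\Wit(u_i))$. It always satisfies $\ip{x_i}{x_i}=\beta$. It satisfies $Ex_i=\tau(u_i)$ if the evaluation outputs 1.

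\begin{lemma}[Short solutions are witnesses]\label{lem:rows}
Let $y\in\Z^b$ have entries of absolute value at most $2k^{\log k+1}$. If $Ey\equiv\tau(u)$ and $\ip yy\equiv\beta$ modulo $2^\ell$, then $C(u,\cdot)$ is satisfiable.
\end{lemma}
\begin{proof}
Since $\log k\le2\lambda$ and $b\le2^{\lambda+2}$, we have $\ip yy\le2^{8\lambda^2+5\lambda+4}<2^\ell$. So $\ip yy=\beta$ holds over $\Z$, and by the bound on the entries so do the partner equations. Two integers that sum to 1 have squares that sum to at least 1, with equality only for $\{0,1\}$. There are $\beta$ pairs, so $y$ is Boolean. The two sides of each remaining equation now differ by at most 4, so they are equal. Hence $y$ is an accepting evaluation of $C(u,\cdot)$.
\end{proof}

\subsubsection{The Sketch}

The next lemma is proved in Section~\ref{sec:sketch}.

\begin{lemma}[Sketch with Sparse Decoding]\label{lem:sketch}
In time $\hO(k)$ one can construct $p=\hO(1)$ partitions of $I$ and, for each part $A$, a list of $\hO(1)$ \emph{test functions} $\psi:A\to R$. Call the parts \emph{cells}, counting parts of different partitions as different, and let $\cC$ be the set of cells. For a table $\delta$ with rows of any length, put
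\[
\sk_A(\delta)=\Bigl(\sum_{i\in A}\psi(i)\,\delta_i\Bigr)_{\psi}.
\]
The following hold.
\begin{itemize}
\item \textbf{Size:} Every cell has at most $w$ points, and $|\cC|=\hO(w)$.
\item \textbf{Expansion:} Every $Z\subseteq I$ meets at least $\min(|Z|,w)$ cells.
\item \textbf{Decoding:} Suppose $\sk_A(\delta)\ne0$ for at most $t$ cells, where $\Lambda t\le w$. Then there is a table $e$ with at most $\Lambda t$ nonzero rows such that $\delta$ and $e$ have the same sum over every bucket, and
\[
\sum_{i\in I}P(\alpha_i)\,\delta_i=\sum_{i\in I}P(\alpha_i)\,e_i\qquad\text{for all $P\in R[X]$ with $\deg P<4w$.}
\]
\end{itemize}
\end{lemma}

The \emph{sketch} of $\delta$ is $(\sk_A(\delta))_{A\in\cC}$. It applies one matrix, with $D=\hO(w)$ rows, to every column of $\delta$. By Fact~\ref{fact:columns}, there is a set $I_0$ of at most $D$ indices such that every table has the same sketch as some table supported on $I_0$. We call the latter a \emph{compression} of the former. By decoding with $t=0$, a table and its compression have the same bucket sums and the same sums against polynomials of degree less than $4w$.

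\subsubsection{The Norm Check}

For any table $x$, set $J\subseteq I$ and index $i\in I$, define
\[
F^J_x=\sum_{j\in J}\frac{x_j}{z-\alpha_j},\qquad
c^J_x(i)=\sum_{j\in J\setminus\{i\}}\frac{\ip{x_i}{x_j}}{\alpha_i-\alpha_j},\qquad
\rho^J_x(i)=\begin{cases}c^J_x(i)/V_J(\alpha_i)&i\notin J,\\0&i\in J,\end{cases}
\]
and let $F_x=F^I_x$. A \emph{norm certificate} consists of a scalar table $\tilde c:I\to R$ and, for each cell $J$, a scalar table $\tilde\rho^J:I\to R$. Given the prescribed table $x$ and another table $\tilde x$, we consider three conditions, where $J$ and $A$ are cells:
\begin{align}
\ip{F_{\tilde x}}{F_{\tilde x}}&\approx\sum_{i\in I}\Bigl(\frac{\beta}{(z-\alpha_i)^2}+\frac{2\tilde c(i)}{z-\alpha_i}\Bigr),\tag{$\mathrm G$}\\
\ip{F^J_x}{F_{\tilde x}-F^J_x}&\approx\sum_{i\in I}\frac{V_J(\alpha_i)\,\tilde\rho^J(i)}{z-\alpha_i}+\sum_{j\in J}\frac{\tilde c(j)-c^J_x(j)}{z-\alpha_j},\tag{$\mathrm L_J$}\\
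\sk_A(\tilde\rho^J)&=\sk_A(\rho^J_x).\tag{$\mathrm S_{J,A}$}
\end{align}
The global condition $(\mathrm G)$ does not involve $x$. The other two involve only its rows in $J\cup A$. The next lemma is proved in Section~\ref{sec:norm}.

\begin{lemma}[Norm Check]\label{lem:norm}
Let $t\le w/(4p\Lambda)$ be a nonnegative integer.
\begin{itemize}
\item \textbf{Completeness:} Suppose $\tilde x$ is a compression of $x$, $\tilde c=c^I_x$, and each $\tilde\rho^J$ is a compression of $\rho^J_x$. Then all the conditions hold.
\item \textbf{Soundness:} Suppose $F_{\tilde x}\approx F_{x'}$ for a table $x'$ that differs from $x$ in at most $\Lambda t$ rows, and $(\mathrm G)$ holds. Suppose all but at most $t$ cells $J$ satisfy $(\mathrm L_J)$ and violate $(\mathrm S_{J,A})$ for at most $t$ cells $A$. Then $\ip{x'_i}{x'_i}=\beta$ in $R$ for every $i\in I$.
\end{itemize}
\end{lemma}

\subsection{Our Construction}

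We prove Theorem~\ref{thm:batch} from Lemmas~\ref{lem:sketch} and~\ref{lem:norm}.

\begin{framed}
\noindent\textbf{Protocol 1: the batch $\MA$ protocol.}

\smallskip\noindent\textbf{Input:} $C$, $\Wit$, and $(u_i)_{i\in I}$.

\noindent\textbf{Parameters:} those of Section~\ref{sec:par}, and $t=\lfloor w/(4p\Lambda)\rfloor$.

\smallskip\noindent\textbf{Message:} a set $I_0$ of at most $D$ indices, a table $\tilde x:I_0\to R^b$, a table $\tilde c:I\to R$, and tables $\tilde\rho^J:I_0\to R$ for all $J\in\cC$. Tables on $I_0$ are extended by zero. The prescribed prover chooses them as in the completeness part of Lemma~\ref{lem:norm}.

\smallskip\noindent\textbf{Verification:} accept if the message has this format and all the following tests pass.
\begin{enumerate}
\item For each bucket $B$, let $\sigma_B=\sum_{i\in B}\tilde x_i$. Test that the entries of $\sigma_B$ lie in $\{0,1,\ldots,k\}$, and that $E\sigma_B=\sum_{i\in B}\tau(u_i)$.
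\item Test $(\mathrm G)$.
\item Repeat $\lceil2|\cC|^2/(t+1)^2\rceil$ times. Choose cells $J$ and $A$ uniformly and independently, compute $x_i$ for $i\in J\cup A$, and test that
\begin{enumerate}
\item $Ex_j=\tau(u_j)$ for all $j\in J$, and $\sk_J(\tilde x)=\sk_J(x)$;
\item $(\mathrm L_J)$ and $(\mathrm S_{J,A})$ hold.
\end{enumerate}
\end{enumerate}
\end{framed}

\paragraph{Completeness.}
All prescribed rows are Boolean and satisfy their equations. The compression $\tilde x$ has the same sketch and bucket sums as $x$. So Tests 1 and 3(a) pass. The other tests pass by Lemma~\ref{lem:norm}.

\paragraph{Soundness.}
Fix a message that passes Tests 1 and 2. If at least $(t+1)^2$ pairs $(J,A)$ fail Test 3, the verifier accepts with probability at most $\exp(-2)<1/3$. So assume that fewer pairs fail. We show that every $C(u_i,\cdot)$ is satisfiable.

Call $J$ \emph{bad} if $(J,A)$ fails for more than $t$ cells $A$. At most $t$ cells are bad. By expansion $|\cC|\ge w>t$, so a cell $J$ that is not bad passes with some $A$. It therefore satisfies Test 3(a) and $(\mathrm L_J)$, which do not depend on $A$.

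\smallskip\noindent\emph{Step 1: decoding.}
The table $\tilde x-x$ has a nonzero sketch only on bad cells. Let $e$ be the table that Lemma~\ref{lem:sketch} gives for it, and put $x'=x+e$. The support $Z$ of $e$ has size at most $\Lambda t$. Moreover, $F_{x'}\approx F_{\tilde x}$, and $\sum_{i\in B}x'_i=\sigma_B$ for every bucket $B$.

\smallskip\noindent\emph{Step 2: the decoded rows are small integer vectors.}
Say that a vector over $R$ is \emph{$M$-bounded} if it is the image of an integer vector with entries in $[-M,M]$. By Test 1, every bucket sum of $e$ is $k$-bounded. Remove the points of $Z$ in rounds. In each round, remove every point that is the only remaining point of $Z$ in some bucket. By Lemma~\ref{lem:bucket}, nothing remains after $\log k+1$ rounds.

If $i$ is removed in round $r$, then $e_i$ is a bucket sum minus at most $k-1$ rows removed earlier. So $e_i$ is $k^r$-bounded, by induction: this is clear for $r=1$, and $k+(k-1)k^{r-1}\le k^r$ for $r\ge2$. Hence every $x'_i$ is $2k^{\log k+1}$-bounded.

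\smallskip\noindent\emph{Step 3: the decoded rows satisfy the equations.}
Let $Z'=\{i:Ex_i\ne\tau(u_i)\}$. Every cell that meets $Z'$ is bad, so $|Z'|\le t$ by expansion. The table $i\mapsto Ex'_i-\tau(u_i)$ is supported on $Z\cup Z'$, which has size at most $w$. By Test 1 its sum over each bucket is zero. If its support were nonempty, Lemma~\ref{lem:bucket} would give a bucket containing exactly one nonzero row. So $Ex'_i=\tau(u_i)$ in $R$ for all $i$.

\smallskip\noindent\emph{Step 4: the decoded rows are short.}
The hypotheses of the soundness part of Lemma~\ref{lem:norm} hold. So $\ip{x'_i}{x'_i}=\beta$ in $R$ for all $i$. Since $\Z/2^\ell\Z$ is a subring of $R$, Lemma~\ref{lem:rows} shows that every $C(u_i,\cdot)$ is satisfiable.

\paragraph{Complexities.}
Recall that $D$, $|\cC|$ and $w$ are $\hO(\sqrt k)$, and that $b\le4s$.
\begin{itemize}
\item Besides $I_0$, the message has at most $Db+k+|\cC|D=\hO(\sqrt k\,s+k)$ ring elements.
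\item The verifier builds the cells and buckets in time $\hO(k)$. In Test 1 it spends $\hO(Db)$ on the sums $\sigma_B$, $\hO(kn)$ on the coordinates of $\tau$ that depend on the statements, and $\hO(s)$ on each of the $\hO(\sqrt k)$ buckets.
\item For Tests 2 and 3 it applies Fact~\ref{fact:fast} and fast multiplication to each of the $b$ columns separately. Test 2 then takes time $\hO(wb+k)$, and each repetition of Test 3 takes time $\hO(ws)$. There are $\hO(1)$ repetitions, because $t+1>w/(4p\Lambda)$.
\item The prover computes $x$, $c^I_x$, and each of the $|\cC|$ tables $\rho^J_x$ in time $\hO(ks)$ apiece, by Fact~\ref{fact:fast}. It finds $I_0$ in time $\hO(D^2k)=\hO(k^2)$. It then compresses $b+|\cC|$ scalar tables in time $\hO(k)$ each. The total is $\hO(k^{3/2}s+k^2)$.
\end{itemize}
This proves Theorem~\ref{thm:batch}. \qed

\subsection{Proof of Lemma~\ref{lem:norm}: Checking Norms by Residues}\label{sec:norm}

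For $i\ne j$ we have
\[
\frac1{(z-\alpha_i)(z-\alpha_j)}=\frac1{(\alpha_i-\alpha_j)(z-\alpha_i)}+\frac1{(\alpha_j-\alpha_i)(z-\alpha_j)} .
\]
Expanding by bilinearity, every table $y$ and every $J\subseteq I$ satisfy
\begin{align}
\ip{F_y}{F_y}&=\sum_{i\in I}\Bigl(\frac{\ip{y_i}{y_i}}{(z-\alpha_i)^2}+\frac{2c^I_y(i)}{z-\alpha_i}\Bigr),\label{eq:global}\\
\ip{F^J_y}{F_y-F^J_y}&=\sum_{i\in I}\frac{V_J(\alpha_i)\,\rho^J_y(i)}{z-\alpha_i}+\sum_{j\in J}\frac{c^I_y(j)-c^J_y(j)}{z-\alpha_j}.\label{eq:local}
\end{align}
For a cell $J$ and a scalar table $\eta$, write $Q_J(\eta)=\sum_iV_J(\alpha_i)\eta(i)/(z-\alpha_i)$. Its first $2w$ coefficients are the sums of $\eta$ against the polynomials $V_J(X)X^r$ with $r<2w$. These have degree less than $3w$, so Lemma~\ref{lem:sketch} applies to them.

\paragraph{Completeness.}
Compression gives $F_{\tilde x}\approx F_x$ and $Q_J(\tilde\rho^J)\approx Q_J(\rho^J_x)$. So $(\mathrm G)$ and $(\mathrm L_J)$ follow from \eqref{eq:global} and \eqref{eq:local} with $y=x$. Condition $(\mathrm S_{J,A})$ holds by the definition of compression.

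\paragraph{Soundness.}
Let $Z$ be the set of rows where $x'$ differs from $x$. Call a cell $J$ \emph{clean} if it is disjoint from $Z$, satisfies $(\mathrm L_J)$, and violates $(\mathrm S_{J,A})$ for at most $t$ cells $A$. Each index lies in $p$ cells, so at most $t+p\Lambda t\le w/2$ cells are not clean.

We first show that $\tilde c=c^I_{x'}$ on every clean cell $J$. Since $x'$ and $x$ agree on $J$, we have $F^J_{x'}=F^J_x$, and $c^J_{x'}(j)=c^J_x(j)$ for $j\in J$. Subtracting \eqref{eq:local} for $y=x'$ from $(\mathrm L_J)$ gives
\begin{equation}\label{eq:diff}
Q_J(\tilde\rho^J-\rho^J_{x'})+\sum_{j\in J}\frac{\tilde c(j)-c^I_{x'}(j)}{z-\alpha_j}\approx0 .
\end{equation}
The table $\tilde\rho^J-\rho^J_x$ has a nonzero sketch on at most $t$ cells. Let $e^J$ be the table that Lemma~\ref{lem:sketch} gives for it. The table $\rho^J_x-\rho^J_{x'}$ is supported on $Z$, because its $i$-th entry involves only row $i$ and the rows in $J$. So
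\[
\eta=e^J+\rho^J_x-\rho^J_{x'}
\]
has at most $2\Lambda t\le w$ nonzero entries, and $Q_J(\eta)\approx Q_J(\tilde\rho^J-\rho^J_{x'})$.

After this substitution, \eqref{eq:diff} is a sum of simple fractions at no more than $2w$ labels. By Fact~\ref{fact:unique}, the total numerator at each label is zero. At $\alpha_j$ with $j\in J$, the series $Q_J(\eta)$ contributes nothing, since $V_J(\alpha_j)=0$. Hence $\tilde c(j)=c^I_{x'}(j)$.

Now let $W=\{i:\tilde c(i)\ne c^I_{x'}(i)\}$. It meets no clean cell, so $|W|\le w/2$ by expansion. Subtracting \eqref{eq:global} for $y=x'$ from $(\mathrm G)$ gives
\[
\sum_{i\in I}\Bigl(\frac{\beta-\ip{x'_i}{x'_i}}{(z-\alpha_i)^2}+\frac{2(\tilde c(i)-c^I_{x'}(i))}{z-\alpha_i}\Bigr)\approx0 .
\]
Every prescribed row satisfies $\ip{x_i}{x_i}=\beta$, so only indices in $Z\cup W$ contribute. There are at most $w$ of them. Fact~\ref{fact:unique} gives $\ip{x'_i}{x'_i}=\beta$ for all $i$. \qed

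\section{$\MA$ Proofs for Bounded-Space Computations}\label{sec:TS}

A \emph{machine} has a read-only input of $n$ bits, a memory of $S$ bits, and $O(1)$ registers of $O(\log T)$ bits. In one step it reads the input or memory bit at an address held in a register, may overwrite it if it is a memory bit, and updates its registers. A step is computed by a circuit constructible in time $\mathrm{polylog}(T)$. A halting configuration is its own successor. Up to polylogarithmic factors, this covers Turing machines with random-access input, as in \cite{WX26}, and word RAMs with $O(\log T)$-bit words and a contiguous memory of $S$ bits.

\begin{theorem}[Formal version of Theorem~\ref{thm:inf-TS}]\label{thm:TS}
Fix a machine $\cM$. Given bounds $T,S$ and an input of length $n$, with $1\le n,S\le T$, the statement that $\cM$ with memory size $S$ accepts within $T$ steps has an $\MA$ protocol with message length and verification time
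\[
\bigl(T^{2/3}S^{1/3}+\sqrt{Tn}\bigr)\cdot2^{O(\sqrt{\log T\log\log T})}.
\]
The prover runs in time $T^{4/3+o(1)}$.
\end{theorem}

\subsection{A Circuit for One Piece}

We use the standard check of random access by sorting \cite{GS89}.

\begin{lemma}\label{lem:piece}
Fix the input and let $1\le L\le T$. In time $\tO(L+S+n)$ one can construct a circuit $C(u,v)$, where $u$ is a pair of configurations, such that $C(u,\cdot)$ is satisfiable exactly when the first configuration leads to the second in $L$ steps. In that case a satisfying $v$ can be computed from $u$ in the same time. Here $\tO$ hides $\mathrm{polylog}(T)$.
\end{lemma}
\begin{proof}
The string $v$ lists the register contents at all times and the bit read in each step. It is computed by simulation. The circuit checks each register update, and compares the first and last register contents with $u$.

It then forms a record (address, time, bit read, bit left behind) for each step. For each address it adds an opening record that leaves the initial content, and a closing record that reads the final content. These contents come from $u$ or from the hardwired input. It sorts the records by address and time with Batcher's network \cite{Bat68}. Finally, it checks that each record reads the bit left by the preceding record with the same address. By induction on time, all checks pass exactly when $v$ is the true run and this run ends in the second configuration.
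\end{proof}

\subsection{Our Construction}

\begin{proof}[Proof of Theorem~\ref{thm:TS}]
Let $k=\lceil\min\{(T/S)^{2/3},\,T/n\}\rceil$ and $L=\lceil T/k\rceil$. The prover sends the configurations at times $0,L,\ldots,kL$. Let $u_1,\ldots,u_k$ be the pairs of consecutive ones. In the same message it sends the proof of Theorem~\ref{thm:batch} for these statements and the circuit of Lemma~\ref{lem:piece}. The verifier checks this proof, that the first configuration is the initial one, and that the last is accepting.

\paragraph{Completeness and Soundness.}
If $\cM$ accepts, all prescribed witnesses are valid. If it does not, any list of configurations that passes the two endpoint checks contains a false pair. The batch verifier then accepts with probability at most $1/3$.

\paragraph{Complexities.}
The circuit has size $s=\tO(T/k+S+n)$, and each statement has $\tO(S)$ bits. Since $k(S+n)=O(T)$, we have $ks=\tO(T)$. The length and verification time are
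\[
\hO\bigl(T/\sqrt k+\sqrt k\,n+kS\bigr).
\]
By the choice of $k$, the first term is at most $\max\{T^{2/3}S^{1/3},\sqrt{Tn}\}$, the second is $O(\sqrt{Tn})$, and the third is $O(T^{2/3}S^{1/3})$. The prover runs in time $\hO(\sqrt k\,T+k^2)=\hO(T^{4/3})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sat}]
The prover sends the claimed value. Exhaustive search checks it in time $2^{n+o(n)}$ and space $2^{o(n)}$, on an input of length $2^{o(n)}$. Apply Theorem~\ref{thm:TS}.
\end{proof}

\section{A Sketch with Sparse Decoding}\label{sec:sketch}

It remains to prove Lemma~\ref{lem:sketch}.

\subsection{Overview}

For any way of labeling the rows, we first build cells such that an error on few cells changes the power sums by a sequence with a short linear recurrence. This is not yet enough. A short recurrence may describe a double pole, which is just what a cheating prover needs in \eqref{eq:diff}. It also says nothing about bucket sums.

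We therefore use chains of labelings, each obtained from the previous one by a quadratic polynomial. Two short recurrent sequences that agree for long enough agree forever, so the first recurrence in a chain determines all the others. Repeated squaring then removes multiple poles. Chains that map each bucket to a single label give the bucket sums.

Formally, a \emph{labeling} is any map $\varphi:I\to R$. For a table $\delta:I\to R^b$ and $P\in R[X]$, put
\[
\delta_\varphi(P)=\sum_{i\in I}P(\varphi(i))\,\delta_i .
\]
Let $K=4q^m$. Then $4w\le K$ and $K+w\le\Delta^h$.

\begin{definition}[Order and models]
An $R$-linear map $\mu:R[X]\to R^b$ has \emph{order at most $d$} if it vanishes on all multiples of some monic polynomial of degree at most $d$. It is a \emph{$d$-model} for $(\delta,\varphi)$ if, in addition, $\mu(P)=\delta_\varphi(P)$ whenever $\deg P<K$.
\end{definition}

\subsection{Cells for One Labeling}

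Fix a labeling $\varphi$. Every element of $R$ is the value at $\theta$ of a unique polynomial over $R_0$ of degree less than $f$. So for each $i$ there is a curve $\gamma_i\in R_0[Y]^h$ of degree less than $f$ with
\[
\gamma_i(\theta)=\bigl(\varphi(i),\,\varphi(i)^{\Delta},\,\ldots,\,\varphi(i)^{\Delta^{h-1}}\bigr).
\]
For each $y\in\F_q$, partition $I$ according to the value of $\gamma_i(\hat y)$ modulo 2, which lies in $\F_q^h$. Split each class into the fewest possible pieces of size at most $w$. These pieces are the \emph{cells of $\varphi$}, and each of the $q$ partitions has at most $q^h+k/w$ of them. The test functions on a cell of the $y$-th partition are the monomials of total degree less than $\ell$ in the coordinates of $\gamma_i(\hat y)$. There are at most $\ell^h$ of these.

\begin{lemma}[Few wrong cells give a short recurrence]\label{lem:one}
Suppose $\sk_A(\delta)\ne0$ for at most $t$ cells $A$ of $\varphi$, and $d=\Lambda t\le w$. Then $(\delta,\varphi)$ has a $d$-model.
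\end{lemma}
\begin{proof}
Consider a cell $A$ of the $y$-th partition, on which $\gamma_i(\hat y)$ reduces to $\xi\in\F_q^h$. For $Q\in R[X_0,\ldots,X_{h-1}]$, let $\mathrm{Tay}_A(Q)$ be the part of total degree less than $\ell$ in the expansion of $Q$ around $\hat\xi$. For $i\in A$, the coordinates of $\gamma_i(\hat y)-\hat\xi$ are multiples of 2, and $2^\ell=0$. Hence
\begin{equation}\label{eq:taylor}
Q(\gamma_i(\hat y))=\mathrm{Tay}_A(Q)(\gamma_i(\hat y))\qquad\text{for all }i\in A.
\end{equation}
In particular, on $A$ the function $i\mapsto Q(\gamma_i(\hat y))$ is an $R$-linear combination of the test functions.

For $P\in R[X]$ of degree less than $\Delta^h$, let $P^*$ be obtained by replacing each $X^r$ with $\prod_jX_j^{r_j}$, where $r=\sum_jr_j\Delta^j$ in base $\Delta$. Then $P^*(\gamma_i(\theta))=P(\varphi(i))$, and $P^*$ has total degree less than $h\Delta$.

\smallskip\noindent\emph{An annihilating polynomial.}
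Call a cell $A$ \emph{wrong} if $\sk_A(\delta)\neq0$, and let $d_0=t\ell^h\le w$. We seek $G\in R[X]$ of degree at most $d_0$ with $\mathrm{Tay}_A(G^*)=0$ for every wrong cell $A$. These are at most $d_0$ homogeneous linear equations in $d_0+1$ unknowns. By Fact~\ref{fact:columns}, there is a solution with a unit coefficient.

We claim that
\begin{equation}\label{eq:annih}
\delta_\varphi(GP)=0\qquad\text{whenever }\deg P<\Delta^h .
\end{equation}
Let $Q=G^*P^*$. The polynomial $Q(\gamma_i(Y))$ has degree less than $2h\Delta f\le q$. By Lagrange interpolation at the $q$ points $\hat y$, there are constants $\kappa_y\in R$, independent of $i$, with $Q(\gamma_i(\theta))=\sum_y\kappa_yQ(\gamma_i(\hat y))$. Therefore
\[
\delta_\varphi(GP)=\sum_{y\in\F_q}\kappa_y\sum_{A}\ \sum_{i\in A}Q(\gamma_i(\hat y))\,\delta_i ,
\]
where $A$ ranges over the $y$-th partition. If $A$ is not wrong, the inner sum is a linear combination of the entries of $\sk_A(\delta)$, so it is zero. If $A$ is wrong, then $G^*(\gamma_i(\hat y))=0$ for every $i\in A$ by \eqref{eq:taylor}. This proves \eqref{eq:annih}.

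\smallskip\noindent\emph{Making it monic.}
Scale $G$ so that its unit coefficient of highest degree is 1, and obtain $G_0$ by deleting all terms of higher degree. Then $G_0$ is monic and $G_0-G$ is a multiple of 2, so $(G_0-G)^\ell=0$. Put
\[
M=G_0^\ell=G_0^\ell-(G_0-G)^\ell=G\cdot H,\qquad\text{where } H=\sum_{j<\ell}G_0^{\,j}(G_0-G)^{\ell-1-j}.
\]
The polynomial $M$ is monic, and both $M$ and $H$ have degree at most $\ell d_0=d$.

Define $\mu(P)=\delta_\varphi(P\bmod M)$. This map has order at most $d$. If $\deg P<K$, then $P-(P\bmod M)=G\cdot HP_1$ for some $P_1$ with $\deg(HP_1)<K+d\le\Delta^h$. So $\mu(P)=\delta_\varphi(P)$ by \eqref{eq:annih}.
\end{proof}

\subsection{Linking Labelings}

\begin{lemma}[Models commute with quadratic maps]\label{lem:link}
Let $\varphi'=g\circ\varphi$, where $g\in R[X]$ has degree at most 2. Let $\mu$ and $\mu'$ be $d$-models for $(\delta,\varphi)$ and $(\delta,\varphi')$, where $d\le w$. Then $\mu'(P)=\mu(P\circ g)$ for every $P\in R[X]$, of any degree.
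\end{lemma}
\begin{proof}
Let $M$ and $M'$ be monic polynomials that witness the orders of $\mu$ and $\mu'$. Let $\chi$ be the characteristic polynomial of multiplication by $g$ on the free $R$-module $R[X]/(M)$. It is monic of degree at most $d$, and $M$ divides $\chi\circ g$ by the Cayley--Hamilton theorem. So both sides of the claimed identity vanish on multiples of $\chi M'$. Dividing by this monic polynomial, we may assume $\deg P<2d$. Then $\deg(P\circ g)<4d\le K$, and
\[
\mu(P\circ g)=\delta_\varphi(P\circ g)=\delta_{\varphi'}(P)=\mu'(P).\qedhere
\]
\end{proof}

\begin{lemma}[Repeated squaring leaves point evaluations]\label{lem:atoms}
Let $\mu:R[X]\to R^b$ have order at most $d\le2^\ell$. There are a finite extension $I'=R'/2R'$ of $I$, a set $Z\subseteq I'$ with $|Z|\le d$, and nonzero vectors $e_a\in R'^{\,b}$ for $a\in Z$, such that for all $P,g\in R[X]$,
\[
\mu\bigl(P(g^{4^\ell})\bigr)=\sum_{a\in Z}P(\alpha_{\bar g(a)})\,e_a ,
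\]
where $\bar g$ is $g$ modulo 2.
\end{lemma}
\begin{proof}
Let $M$ witness the order of $\mu$. If $M=1$ then $\mu=0$, and we take $Z$ empty. Otherwise let $I'$ be a splitting field of $M$ modulo 2, and let $Z$ be the set of its roots. Extend $\mu$ linearly to $R'[X]$. It still vanishes on multiples of $M$, so it is defined on $\mathcal A=R'[X]/(M)$.

The finite commutative ring $\mathcal A$ is a product of local rings, one for each maximal ideal. Since 2 is nilpotent, the maximal ideals are $(2,X-\hat a)$ for $a\in Z$. Let $1=\sum_a\varepsilon_a$ be the corresponding decomposition into idempotents, and put $e_a=\mu(\varepsilon_a)$.

In the local ring $\varepsilon_a\mathcal A$, the element $g(X)-g(\hat a)$ lies in the maximal ideal, so it is nilpotent. Modulo 2, this ring is an $I'$-algebra of dimension at most $d\le2^\ell$, so the $2^\ell$-th power of that element vanishes there. Hence $g(X)^{2^\ell}\equiv g(\hat a)^{2^\ell}\pmod 2$ in $\varepsilon_a\mathcal A$. Fact~\ref{fact:lift} gives $g(X)^{4^\ell}=g(\hat a)^{4^\ell}=\alpha_{\bar g(a)}$ in this ring. So
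\[
P(g^{4^\ell})=\sum_{a\in Z}P(\alpha_{\bar g(a)})\,\varepsilon_a\qquad\text{in }\mathcal A.
\]
Apply $\mu$, and discard the points with $e_a=0$.
\end{proof}

\subsection{The Complete Sketch}

\paragraph{Construction.}
Let $U$ be the zero subspace of $I$ or one of the kernels $U_y$. Choose an $\F_2$-basis $\zeta_1,\ldots,\zeta_r$ of $U$, and define polynomials over $I$ by
\[
L_0=X,\qquad L_j=g_j\circ L_{j-1},\qquad\text{where } g_j=X^2-L_{j-1}(\zeta_j)X .
\]
By induction, $L_j$ is additive, is monic of degree $2^j$, and vanishes on the span of $\zeta_1,\ldots,\zeta_j$. So the roots of $L_U:=L_r$ are exactly the elements of $U$. In any extension of $I$, two elements have the same image under $L_U$ exactly when they lie in the same coset of $U$.

Lift each $g_j$ to a quadratic $\hat g_j\in R[X]$, and let $\hat L_U=\hat g_r\circ\cdots\circ\hat g_1$, which is $X$ if $r=0$. The \emph{chain of $U$} starts at the labeling $\varphi_0(i)=\hat\imath$. It then applies $\hat g_1,\ldots,\hat g_r$ and $2\ell$ squarings, one at a time. Its last labeling is
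\[
i\mapsto\hat L_U(\hat\imath)^{4^\ell}=\alpha_{L_U(i)} .
\]
Our cells are the cells of every labeling in these $q+1$ chains. We add the $q$ partitions into buckets, with each bucket split into the fewest possible pieces of size at most $w$, and with the single test function 1.

\paragraph{Size and Expansion.}
There are at most $(q+1)(\log k+2\ell+1)$ labelings, so $p=\hO(1)$. Each partition has at most $q^h+k/w=\hO(w)$ cells, by \eqref{eq:par}. Computing the labels, curves and test functions takes time $\hO(1)$ per index, and the partitions are found by sorting. Expansion follows by applying Lemma~\ref{lem:bucket} to a subset of $Z$ of size $\min(|Z|,w)$, because distinct buckets contribute distinct cells.

\paragraph{Decoding.}
Suppose $\sk_A(\delta)\ne0$ for at most $t$ cells, and $d=\Lambda t\le w$. By Lemma~\ref{lem:one}, we can fix a $d$-model for each labeling in the chains. Let $\mu$ be the model for their common first labeling $\varphi_0$. Since $w\le k\le2^\ell$, Lemma~\ref{lem:atoms} applies to $\mu$ and gives $I'$, $Z$ and $(e_a)_{a\in Z}$.

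Apply Lemma~\ref{lem:link} along the chain of $U$. It shows that the model for the last labeling is $P\mapsto\mu(P(\hat L_U^{4^\ell}))$. By the definition of a model and Lemma~\ref{lem:atoms},
\begin{equation}\label{eq:master}
\sum_{i\in I}P(\alpha_{L_U(i)})\,\delta_i=\sum_{a\in Z}P(\alpha_{L_U(a)})\,e_a\qquad\text{whenever }\deg P<K .
\end{equation}
By linearity this also holds for $P$ with coefficients in $R'$.

Take $U=U_y$. The set $L_U(I)\cup L_U(Z)$ has at most $q^m+w\le K$ elements, and their labels are distinct modulo 2. So we can choose $P$ in \eqref{eq:master} to be 1 at any one of these labels and 0 at the others. It follows that for every coset $B$ of $U_y$ in $I'$,
\begin{equation}\label{eq:coset}
\sum_{i\in B\cap I}\delta_i=\sum_{a\in B\cap Z}e_a .
\end{equation}

We claim that $Z\subseteq I$. Suppose $a_0\in Z\setminus I$. The set $(Z-a_0)\cap I$ is nonempty and has size at most $w$. By Lemma~\ref{lem:bucket}, some bucket $B_0$ meets it in exactly one point. Then $B=a_0+B_0$ is a coset of some $U_y$ that is disjoint from $I$ and contains exactly one point $a$ of $Z$. Equation \eqref{eq:coset} gives $e_a=0$, a contradiction.

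Put $e_i=0$ for $i\in I\setminus Z$. By \eqref{eq:coset}, $\delta$ and $e$ have the same sum over every bucket. Equation \eqref{eq:master} for the zero subspace says that $\sum_iP(\alpha_i)\delta_i=\sum_iP(\alpha_i)e_i$ whenever $\deg P<K$, and $K\ge4w$. Finally, for $a\in Z$, choose $P\in R[X]$ of degree less than $|Z|$ that is 1 at $\alpha_a$ and 0 at the other labels of $Z$. This shows that $e_a\in R^b$. So $e$ is a table over $R$ with at most $\Lambda t$ nonzero rows, and Lemma~\ref{lem:sketch} follows. \qed

\end{document}
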